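\documentclass{amsart}
\usepackage{amsmath,amssymb,stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\K}{\mathcal K}
\newcommand{\C}{\mathcal C}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\id}{\operatorname{id}}
\numberwithin{equation}{section}

\begin{document}

\title[Shrinking solitons and isotropic curvature]{On gradient shrinking solitons with nonnegative isotropic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete gradient shrinking Ricci soliton of dimension $n\ge4$ with nonnegative isotropic curvature is locally symmetric. No pinching condition and no bound on the curvature is assumed. In particular, if the isotropic curvature is positive, the soliton is a finite quotient of $\Sph^n$ or $\Sph^{n-1}\times\R$. This answers a question of Naff.
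\end{abstract}

\maketitle

\section{Introduction}

Our aim is to extend a theorem of Ni and Wallach on four dimensional gradient shrinking solitons to all dimensions $n\ge 4$, assuming nothing but a sign for the isotropic curvature. Their result \cite{NW} reads as follows.

\begin{theorem}\label{nw}
Let $M^4$ be a complete gradient shrinking soliton whose curvature operator is nonnegative and whose isotropic curvature is positive. If the curvature and Hamilton's pinching quotient $B_3^2/((A_1+A_2)(C_1+C_2))$ grow at most exponentially, then $M$ is covered by $\Sph^4$ or by $\Sph^3\times\R$.
\end{theorem}

Here a \emph{gradient shrinking soliton} is a connected Riemannian manifold $(M^n,g)$ with a function $f$ such that
\begin{equation}\label{soliton}
\Ric+\nabla^2f=\tfrac12 g,\qquad S+|\nabla f|^2=f,
\end{equation}
where $S$ is the scalar curvature. The second equation only fixes the additive constant in $f$. The \emph{isotropic curvature} \cite{MM} of an orthonormal four-frame $\{e_1,e_2,e_3,e_4\}$ is
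\begin{equation}\label{iso}
R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}.
\end{equation}
We say that $M$ has positive (nonnegative) isotropic curvature if (\ref{iso}) is positive (nonnegative) for every four-frame. It has \emph{uniformly} positive isotropic curvature if (\ref{iso}) is at least $\theta S>0$ for a constant $\theta>0$. It is \emph{weakly PIC1} if $M\times\R$ has nonnegative isotropic curvature.

In dimension four, Li, Ni and Wang \cite{LNW} removed the auxiliary hypotheses from Theorem \ref{nw}, and also classified the solitons with nonnegative isotropic curvature. Like \cite{NW}, they rely on the splitting of $\wedge^2(\R^4)$ and on the estimates of Hamilton \cite{H97}. In arbitrary dimension, Munteanu and Wang \cite{MW} classified the solitons with nonnegative curvature operator, and Li and Ni \cite{LN} those which are weakly PIC1.

For isotropic curvature in higher dimensions the basic tool is a family of invariant cones, constructed by Brendle \cite{B19} for $n\ge12$. The construction was extended to $n\ge9$ by Z.~Chen \cite{ZC1} and recently to all $n\ge5$ by Brendle and Tsiamis \cite{BT}; see also \cite{Cho} for $n=7,8$. With these cones, the solitons with \emph{uniformly} positive isotropic curvature were classified by Naff \cite{Na} for $n\ge12$, by Z.~Chen \cite{ZC2} for $n\ge9$, and in \cite[Corollary 1.2]{BT} for all $n$. For ancient solutions see \cite{CL}.

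Naff \cite{Na} asked whether the uniformity can be dropped. The difficulty is that on a noncompact soliton the curvature might leave every one of the cones near infinity. Z.~Chen \cite{ZC2} gave a positive answer under two further assumptions: that $\nabla^2f$ is $2$-nonnegative, which forces the curvature to be bounded, and that the curvature is weakly PIC1 at some point. For nonnegative isotropic curvature and $n\ge5$, Li and Ni \cite{LN} showed that the Ricci tensor is $2$-nonnegative. We obtain the full classification.

\begin{theorem}\label{main}
Let $(M^n,g,f)$, $n\ge4$, be a complete gradient shrinking soliton.

\textup{(i)} If $M$ has nonnegative isotropic curvature, then it is a finite quotient of $N\times\R^k$, where $0\le k\le n$ and $N$ is a compact simply connected symmetric space with $\Ric_N=\frac12g_N$ \textup{(}a point if $k=n$\textup{)}.

\textup{(ii)} If $M$ has positive isotropic curvature, then it is a finite quotient of the round $\Sph^n$ or of the round $\Sph^{n-1}\times\R$.
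\end{theorem}

The new cases are $n\ge5$. Every product in (i) is a shrinking soliton with nonnegative curvature operator, so the list cannot be shortened. When $n=4$, both orientations of the frame are needed in (i), since on a K\"ahler example such as that of \cite{FIK} the quantity (\ref{iso}) is nonnegative for all frames of one orientation. We do not address the case of strict positivity for one orientation, which is studied in \cite{CX}.

The method also shows that the curvature condition need not be checked everywhere. Write $|R|^2=\sum R_{ijkl}^2$.

\begin{corollary}\label{cor}
The conclusion of Theorem \ref{main}\textup{(i)} holds as soon as the isotropic curvature is nonnegative on the set $\{f\le n+28n|R|\}$. In particular, if $|R|\le\Lambda$, it suffices to assume this on the compact set $\{f\le n+28n\Lambda\}$.
\end{corollary}

The main step is Proposition \ref{prop}. It provides one compact subset of $M$ such that any sufficiently large invariant cone which contains the curvature on this subset contains it everywhere. To prove this we measure the distance from the cone as in \cite{BCW} and integrate against $e^{-f}$ as in \cite{NW,LNW}. The distance satisfies a linear differential inequality, and a Hardy inequality absorbs any potential in it which is at most $a^2S+o(f)$ with $a<1$. To bound the potential where $S$ is comparable to $f$, we pass to a steady soliton at infinity. There the borderline case $a=1$ would produce a noncollapsed steady K\"ahler soliton, and a theorem of Deng and Zhu \cite{DZ} rules this out. From the preprint \cite{BT} we use only the algebraic statement recorded as Theorem \ref{bt} below.

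\section{A preliminary result}

We identify tangent spaces with $\R^n$ by means of orthonormal frames. For an algebraic curvature tensor $R$ we write $\Ric=(R_{ij})$ and $S=S(R)$ for its contractions. Let $\owedge$ be the Kulkarni--Nomizu product, let $I=\frac12g\owedge g$ be the curvature tensor of the unit sphere, and put
$$
Q(R)_{ijkl}=\sum_{p,q}\left(R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}\right).
$$
Then (see \cite{BW,B10})
\begin{equation}\label{shift}
Q(R+\ell I)=Q(R)+2\ell\,\Ric\owedge g+2(n-1)\ell^2I .
\end{equation}
On a shrinking soliton, with $\Delta_f=\Delta-\nabla_{\nabla f}$, one has the standard identities
\begin{equation}\label{eqs}
\begin{aligned}
\Delta_fR&=R-Q(R),&\qquad \Delta_fR_{ij}&=R_{ij}-2\textstyle\sum_{k,l}R_{ikjl}R_{kl},\\
\Delta_fS&=S-2|\Ric|^2,& \Delta_ff&=\tfrac n2-f.
\end{aligned}
\end{equation}

All solitons below are complete. A gradient shrinking or steady soliton generates a complete ancient Ricci flow \cite{Z}. By \cite{Ch} it has $S\ge0$, and nonnegative sectional curvature if its dimension is at most three. A shrinking soliton therefore satisfies $0\le S\le f$, and $S>0$ unless it is flat $\R^n$. Its fundamental group is finite \cite{Wy}. By \cite{CZ}, $f$ is proper and grows quadratically, and the volume grows at most polynomially. Hence $\int_M(1+f)^2e^{-f}<\infty$.

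We quote three results. The first collects Theorem 1.3, Proposition 4.1, and Theorems 3.1 and 1.2 of \cite{LN}.

\begin{theorem}[Li--Ni]\label{ln}
\textup{(a)} A complete ancient Ricci flow which is weakly PIC1 has nonnegative complex sectional curvature. A complete ancient K\"ahler--Ricci flow with nonnegative orthogonal bisectional curvature has nonnegative bisectional curvature.

\textup{(b)} A gradient shrinking soliton of dimension $n\ge5$ with nonnegative isotropic curvature satisfies $R_{11}+R_{22}\ge0$ for all orthonormal $e_1,e_2$.

\textup{(c)} If a gradient shrinking soliton is weakly PIC1, or is K\"ahler with nonnegative orthogonal bisectional curvature, then its universal cover is the product of a compact symmetric space and a Euclidean space.
\end{theorem}

\begin{theorem}[Brendle \cite{B10}]\label{einstein}
A compact Einstein manifold of dimension at least four with nonnegative isotropic curvature is locally symmetric. If the isotropic curvature is positive, the sectional curvature is constant.
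\end{theorem}

The third needs some notation. Let $\Xi$ be the compact set of all linear functionals of the two forms
\begin{align}
\xi(R)&=\tfrac14\left(R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}\right),\label{xi1}\\
\xi(R)&=\tfrac1{2(n-1)}\left(R_{11}+R_{22}\right),\label{xi2}
\end{align}
taken over all orthonormal frames. Each has $\xi(I)=1$. For $\theta>0$ set
$$
\K=\{R:\ \xi(R)\ge0\ \text{ for all }\xi\in\Xi\},\qquad
\K_\theta=\{R\in\K:\ \xi(R)\ge\theta S\ \text{ for all }\xi\in\Xi\}.
$$
The sets $\K_\theta$ increase as $\theta$ decreases. They contain $I$ in their interior when $\theta\le\theta_0:=\frac1{2n(n-1)}$. By Theorem \ref{ln}(b), a shrinking soliton of dimension $n\ge5$ with nonnegative isotropic curvature has $R\in\K$ everywhere.

By a \emph{cone} we always mean a closed, convex, $O(n)$-invariant cone of algebraic curvature tensors. A cone $\C$ is \emph{invariant} if $Q(R)$ lies in the tangent cone of $\C$ at $R$ for every $R\in\partial\C$. It is \emph{transversally invariant} if $Q(R)$ lies in the interior of this tangent cone for every $R\in\partial\C\setminus\{0\}$. A family of cones is \emph{continuous} if their intersections with the unit ball vary continuously in the Hausdorff distance.

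\begin{theorem}[Brendle--Tsiamis]\label{bt}
For $n\ge5$ there is a continuous family $\hat\C(\beta)$, $0<\beta<B$, of transversally invariant cones with the following properties.

\textup{(a)} For every $\theta>0$ there is $\beta$ such that $\K_\theta\subset\hat\C(\beta)$.

\textup{(b)} A tensor which belongs to every $\hat\C(\beta)$ is weakly PIC1.
\end{theorem}

This is contained in \cite[Theorem 1.3]{BT}. Property (a) follows from part (i) there by letting $N\to0$, and (b) follows from part (ii).

If a cone $\C$ contains $I$ in its interior, let $\Phi(\C)$ be the set of linear functionals $\varphi$ with $\varphi(I)=1$ and $\varphi\ge0$ on $\C$. This set is compact, and $R\in\C$ if and only if $\varphi(R)\ge0$ for all $\varphi\in\Phi(\C)$.

\begin{lemma}\label{alg}
\textup{(a)} There is a constant $c_n$ such that $|R|\le c_nS$ for all $R\in\K$.

\textup{(b)} A functional which belongs to $\Phi(\K_\theta)$ for every $\theta\in(0,\theta_0]$ is a convex combination of elements of $\Xi$.
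\end{lemma}

\begin{proof}
(a) The average of $R$ over $SO(n)$ is $\frac{S}{n(n-1)}I$. So $S\ge0$ on $\K$, and $S=0$ forces $\xi(R)=0$ for all $\xi\in\Xi$. In that case $\Ric=0$. Replacing $e_4$ by $-e_4$ we also get $R_{1234}=0$ in every frame, so the Weyl tensor vanishes and $R=0$. The claim follows by compactness.

(b) If $R\in\K$ and $\varepsilon>0$, then $R+\varepsilon I\in\K_\theta$ for small $\theta$. Hence such a functional $\varphi$ is nonnegative on $\K$. If $\varphi$ were outside the convex hull of $\Xi$, which is compact, there would be a tensor $R$ with $\varphi(R)<m:=\min_{\xi\in\Xi}\xi(R)$. Then $R-mI\in\K$ and $\varphi(R-mI)<0$, a contradiction.
\end{proof}

Next we set up the integration argument. Let $u$ be a compactly supported Lipschitz function on a shrinking soliton and let $0\le a<1$. Expanding $\int_M|\nabla u-au\nabla f|^2e^{-f}\ge0$ and integrating by parts gives
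$$
\int_M|\nabla u|^2e^{-f}\ge\int_M\left(-a\Delta_ff-a^2|\nabla f|^2\right)u^2e^{-f}.
$$
By (\ref{soliton}) and (\ref{eqs}) this is the Hardy inequality
\begin{equation}\label{hardy}
\int_M|\nabla u|^2e^{-f}\ge\int_MW_a\,u^2e^{-f},\qquad W_a=a^2S+a(1-a)f-\frac{an}2 .
\end{equation}
Inequalities of this kind are well known; see \cite[Section 4]{LYZ} for related maximum principles on exterior domains. It will be important that $a$ may be taken close to $1$.

Let $\C$ be a cone with $I$ in its interior, and let $P$ be a smooth field of algebraic curvature tensors on $M$. We define the \emph{defect} of $P$ with respect to $\C$ by
$$
\ell(x)=\min\{t\ge0:\ P(x)+tI\in\C\}=\max\Big\{0,\ \sup_{\varphi\in\Phi(\C)}\big(-\varphi(P(x))\big)\Big\}.
$$

\begin{lemma}\label{vanish}
Let $M$ be a gradient shrinking soliton and $0\le a<1$. Assume that $\ell\le c(1+f)$ for a constant $c$. Assume also that at each point where $\ell>0$ there is $\varphi\in\Phi(\C)$ with
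$$
\varphi(P)=-\ell,\qquad -\varphi(\Delta_fP)\ge(1-W_a)\ell .
$$
Then $P\in\C$ everywhere.
\end{lemma}

\begin{proof}
In a local orthonormal frame, $\ell$ is a supremum of functions with locally uniform $C^2$ bounds. So it is locally semiconvex, hence locally Lipschitz and twice differentiable almost everywhere. We claim that
\begin{equation}\label{sub}
\Delta_f\ell\ge(1-W_a)\ell
\end{equation}
at each point $x$ of twice differentiability. If $\ell(x)=0$, this holds because $x$ is a minimum point. Otherwise take $\varphi$ as in the hypothesis and extend the frame at $x$ by parallel transport along radial geodesics. The function $-\varphi(P)$ touches $\ell$ from below at $x$, and its $f$-Laplacian there is $-\varphi(\Delta_fP)$. This proves the claim. The singular part of the Hessian of a semiconvex function is nonnegative, so (\ref{sub}) holds in the sense of distributions.

Test (\ref{sub}) with $\chi^2\ell e^{-f}$, where $\chi$ is Lipschitz with compact support. This gives
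$$
\int_M\left(|\nabla(\chi\ell)|^2+(1-W_a)\chi^2\ell^2\right)e^{-f}\le\int_M|\nabla\chi|^2\ell^2e^{-f}.
$$
By (\ref{hardy}) the left side is at least $\int_M\chi^2\ell^2e^{-f}$. Choose $\chi=1$ on a ball of radius $r$ with $|\nabla\chi|\le1/r$, and let $r\to\infty$. Since $\int_M\ell^2e^{-f}<\infty$, we get $\ell\equiv0$.
\end{proof}

Suppose in particular that $P=R$ and that $\C$ is invariant. If $\ell>0$ and $\varphi\in\Phi(\C)$ satisfies $\varphi(R)=-\ell$, then $\varphi$ supports $\C$ at $R+\ell I$. Thus $\varphi(Q(R+\ell I))\ge0$, and (\ref{shift}) and (\ref{eqs}) yield
\begin{equation}\label{defect}
-\varphi(\Delta_fR)=\ell+\varphi(Q(R))\ge\big(1-2\varphi(\Ric\owedge g)-2(n-1)\ell\big)\,\ell .
\end{equation}

Call an orthonormal four-frame \emph{null} if (\ref{iso}) vanishes on it. We shall use the strong maximum principle of Brendle and Schoen \cite{BS2}: on a Ricci flow with nonnegative isotropic curvature, at any time after the initial one, the set of null frames is invariant under parallel transport. The statement in \cite{BS2} is for compact manifolds, but its proof, an application of Bony's maximum principle on the frame bundle, is local; see also the appendix of \cite{Wi}. It therefore applies to solitons. The next lemma follows the holonomy argument of \cite{BS2}.

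\begin{lemma}\label{null}
Let $X^n$, $n\ge4$, be a simply connected gradient shrinking or steady soliton with nonnegative isotropic curvature and $S>0$. Suppose that $X$ has a null frame. Then $X$ has nonnegative complex sectional curvature, or $X$ is K\"ahler with nonnegative bisectional curvature. If $n=4$, the second alternative holds.
\end{lemma}

\begin{proof}
On a K\"ahler manifold the orthogonal bisectional curvatures are, up to a positive factor, isotropic curvatures. So if $X$ is K\"ahler, Theorem \ref{ln}(a) gives the second alternative.

Let $n=4$ and orient $X$ by the null frame. Let $A$ be the block of the curvature operator on $\wedge_+$, which has trace $S/4$. For a positively oriented frame, (\ref{iso}) equals $2\langle(\frac S4\id-A)\omega,\omega\rangle$, where $\omega=\frac1{\sqrt2}(e_1\wedge e_2+e_3\wedge e_4)$. Every unit element of $\wedge_+$ arises in this way. Thus $\frac S4\id-A$ is nonnegative, and its kernel is nontrivial and invariant under parallel transport. Its trace is $S/2>0$, so the kernel has rank one or two. In either case $\wedge_+$ has a parallel line subbundle. As $X$ is simply connected, it carries a nonzero parallel self-dual form and is K\"ahler.

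Now let $n\ge5$. If $X$ is reducible, it is a nontrivial Riemannian product. Each factor is a soliton, as one sees by restricting the potential. A factor of dimension at most three has nonnegative curvature operator. A factor of dimension at least four is weakly PIC1, so Theorem \ref{ln}(a) applies to it. Hence all factors have nonnegative complex sectional curvature, and so does $X$.

If $X$ is irreducible, Berger's theorem shows that the holonomy group is $SO(n)$, or $X$ is K\"ahler, or $X$ is Einstein. In the first case a whole $SO(n)$-orbit of frames would be null, and averaging would give $S=0$. The second case was treated above. In the third, $X$ is compact by Myers' theorem and symmetric by Theorem \ref{einstein}, so its curvature operator is nonnegative.
\end{proof}

We can now prove two special cases of Theorem \ref{main}. The continuity argument in case (b) is a version of those in \cite{Na,CL}.

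\begin{proposition}\label{special}
Let $M^n$, $n\ge5$, be a nonflat gradient shrinking soliton with nonnegative isotropic curvature. Suppose that

\textup{(a)} $M$ has a null frame, or

\textup{(b)} there is $\beta$ such that $R\in\hat\C(\beta)$ at every point of $M$.

\noindent Then the conclusion of Theorem \ref{main}\textup{(i)} holds.
\end{proposition}

\begin{proof}
It is enough to verify the hypothesis of Theorem \ref{ln}(c) on the universal cover. Indeed, $\pi_1(M)$ is finite. Moreover $\Delta f$ is constant on the compact symmetric factor $N$, so $f$ is constant on $N$ and $\Ric_N=\frac12g_N$. Case (a) thus follows from Lemma \ref{null}.

In case (b), let $J$ be the set of $\beta\in(0,B)$ such that $R\in\hat\C(\beta)$ on all of $M$. It is nonempty and closed. We show that it is open. Then $J=(0,B)$, and $M$ is weakly PIC1 by Theorem \ref{bt}(b).

Let $\beta\in J$ and $\C=\hat\C(\beta)$. By transversality $\C$ has nonempty interior. Since $\C$ contains a tensor with $S>0$, so does its interior. Averaging over $O(n)$ shows that $I$ is an interior point. By transversality and compactness there is $c>0$ such that
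\begin{equation}\label{trans}
\varphi(Q(T))\ge c|T|^2\qquad\text{whenever } T\in\C,\ \varphi\in\Phi(\C),\ \varphi(T)=0 .
\end{equation}

For $\varepsilon>0$ let $\ell$ be the defect of $P=R-\varepsilon SI$. Then $0\le\ell\le\varepsilon S\le\varepsilon f$. At a point where $\ell>0$, choose $\varphi\in\Phi(\C)$ with $\varphi(P)=-\ell$ and apply (\ref{trans}) to $T=P+\ell I$. As $|T-R|\le\varepsilon S|I|$, we obtain $\varphi(Q(R))\ge\frac c2|R|^2\ge2\varepsilon|\Ric|^2$, provided $\varepsilon$ is small in terms of $\C$ alone. By (\ref{eqs}),
$$
-\varphi(\Delta_fP)=\ell+\varphi(Q(R))-2\varepsilon|\Ric|^2\ge\ell .
$$
Lemma \ref{vanish} with $a=0$ shows that $R-\varepsilon SI\in\C$ on $M$. By Lemma \ref{alg}(a), the tensors $R(x)/|R(x)|$, $x\in M$, lie in $\C+\frac{\varepsilon}{c_n}I$. They therefore lie in a compact subset of the interior of $\C$. By continuity and convexity of the cones, this subset is contained in $\hat\C(\beta')$ for all $\beta'$ near $\beta$.
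\end{proof}

It remains to show that a soliton without null frames satisfies (b).

\begin{remark}
If $S=o(f)$ at infinity, the curvature terms in (\ref{defect}) are eventually smaller than $W_{1/2}=\frac14(S+f-n)$, and the limiting argument below is not needed. In general we only know that $S\le f$, and the precise size of $2\varphi(\Ric\owedge g)$ matters.
\end{remark}

\section{The proof}

We begin by computing the potential in (\ref{defect}) for the functionals in $\Xi$. The Ricci tensor of $\Ric\owedge g$ is $(n-2)\Ric+Sg$. Hence
\begin{equation}\label{pot}
2\xi(\Ric\owedge g)=
\begin{cases}
R_{11}+R_{22}+R_{33}+R_{44}&\text{for $\xi$ as in (\ref{xi1}),}\\[2pt]
\frac{2}{n-1}S+2(n-2)\xi(R)&\text{for $\xi$ as in (\ref{xi2}).}
\end{cases}
\end{equation}

A manifold is called \emph{$\kappa$-noncollapsed} if every ball $B(x,r)$, $r>0$, on which $|R|\le r^{-2}$ has volume at least $\kappa r^n$. This property is scale invariant, and it passes to smooth pointed limits and to covers. It also passes from $Y\times\R^k$ to $Y$, with a different $\kappa$. We need two known facts.
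\begin{itemize}
\item Every complete gradient shrinking soliton is $\kappa$-noncollapsed for some $\kappa>0$ (Li and Wang \cite[Section 9]{LW}). No curvature assumption is required.
\item A $\kappa$-noncollapsed gradient steady K\"ahler--Ricci soliton with bounded nonnegative bisectional curvature is flat (Deng and Zhu \cite[Theorem 1.3]{DZ}).
\end{itemize}

\begin{proposition}\label{steady}
Let $(X^n,h,F)$, $n\ge5$, be a $\kappa$-noncollapsed gradient steady soliton with bounded curvature, nonnegative isotropic curvature and $S>0$. If $\xi\in\Xi$ and $\xi(R)=0$ at some point, then $2\xi(\Ric\owedge h)<S$ at that point.
\end{proposition}

\begin{proof}
For $\xi$ of the form (\ref{xi2}) this is immediate from (\ref{pot}). Otherwise $\xi$ comes from a null frame $\{e_1,\dots,e_4\}$, which we complete to an orthonormal basis. By (\ref{pot}) we have to show that $\sum_{p\ge5}R_{pp}>0$. We may assume that $X$ is simply connected.

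By Lemma \ref{null}, $X$ has nonnegative sectional curvature or is K\"ahler with nonnegative bisectional curvature. In both cases $\Ric\ge0$, and the symmetric tensor $\sum_{k,l}R_{ikjl}R_{kl}$ is nonnegative. (In the K\"ahler case use an eigenbasis of $\Ric$ consisting of pairs $v,Jv$.) By Hamilton's strong maximum principle \cite[Section 8]{H86}, the kernel of $\Ric$ is a parallel distribution. The corresponding de Rham factor is Ricci flat with nonnegative sectional or bisectional curvature, so it is a Euclidean space.

Suppose that $\sum_{p\ge5}R_{pp}=0$. Then $e_5,\dots,e_n$ are tangent to this Euclidean factor. Thus $X=Y^4\times\R^{n-4}$, with $e_1,\dots,e_4$ tangent to $Y$. The factor $Y$ is a simply connected noncollapsed steady soliton with bounded curvature, nonnegative isotropic curvature and $S>0$, and it has a null frame. By the four dimensional case of Lemma \ref{null}, it is K\"ahler with nonnegative bisectional curvature. The theorem of Deng and Zhu shows that $Y$ is flat, which contradicts $S>0$.
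\end{proof}

We transfer this inequality to a shrinking soliton by rescaling at infinity. That steady solitons arise in this way is well known; compare \cite{CFSZ}.

\begin{lemma}\label{limit}
Let $M^n$, $n\ge5$, be a noncompact gradient shrinking soliton with nonnegative isotropic curvature. There are $a\in(0,1)$, $\sigma>0$ and an integer $j_0\ge1/\theta_0$ such that
$$
2\varphi(\Ric\owedge g)\le a^2S+\big(a(1-a)-2\sigma\big)f
$$
at every point with $f\ge j_0$, for every $\varphi\in\Phi(\K_{1/j_0})$ with $\varphi(R)\le0$ at that point.
\end{lemma}

\begin{proof}
For an integer $j\ge1/\theta_0$, let $E_j\subset\R^2$ be the closure of the set of pairs
\begin{equation}\label{pairs}
\left(\frac{S(x)}{f(x)},\ \frac{2\varphi(\Ric(x)\owedge g)}{f(x)}\right),\qquad f(x)\ge j,\quad \varphi\in\Phi(\K_{1/j}),\quad\varphi(R(x))\le0 .
\end{equation}
By Lemma \ref{alg}(a) we have $|R|\le c_nS\le c_nf$, and all these functionals lie in the compact set $\Phi(\K_{\theta_0})$. So the $E_j$ form a decreasing sequence of compact sets, possibly empty. Let $E$ be their intersection. We claim that
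\begin{equation}\label{claim}
\text{every }(s,v)\in E\text{ satisfies } s=v=0\text{, or } s>0\text{ and }v<s .
\end{equation}

Let $(s,v)\in E$. Choose points $x_j$ and functionals $\varphi_j$ as in (\ref{pairs}) whose pairs converge to $(s,v)$. After passing to a subsequence, $R(x_j)/f(x_j)\to R_\infty\in\K$ and $\varphi_j\to\varphi$. Then
$$
s=S(R_\infty),\qquad v=2\varphi(\Ric(R_\infty)\owedge g),\qquad\varphi(R_\infty)\le0 .
$$
If $s=0$, then $R_\infty=0$ and $v=0$. Assume that $s>0$. By Lemma \ref{alg}(b) we can write $\varphi=\sum t_\alpha\xi_\alpha$ with $\xi_\alpha\in\Xi$, $t_\alpha>0$ and $\sum t_\alpha=1$. Since $R_\infty\in\K$, we have $\xi_\alpha(R_\infty)=0$ for every $\alpha$. So $v<s$ follows from Proposition \ref{steady} once $R_\infty$ is realized as the curvature at a point of a steady soliton as in that proposition.

To construct this soliton, put $g_j=f(x_j)g$ and $F_j=f-f(x_j)$. Then
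\begin{equation}\label{rescaled}
\Ric(g_j)+\nabla^2F_j=\frac{g_j}{2f(x_j)},\qquad S(g_j)+|\nabla F_j|^2_{g_j}=\frac{f}{f(x_j)} .
\end{equation}
Since $|\nabla\sqrt f|\le\frac12$, the quotient $f/f(x_j)$ tends to $1$ uniformly on $B_{g_j}(x_j,r)$ for each fixed $r$. The Ricci flow of the soliton is $g(t)=(1-t)\psi_t^*g$, where $\psi_t$ is generated by $\nabla f/(1-t)$ and $\psi_0=\id$. For $t\le0$ we have $f\circ\psi_t\le f$, and hence $|R|(y,t)\le c_nf(y)$. Shi's local estimates \cite{Sh}, applied at the scale $f^{-1/2}$, give $|\nabla^kR|\le C_kf^{1+k/2}$ on $\{f\ge1\}$.

Thus the curvature of $g_j$ and each of its derivatives are bounded on $B_{g_j}(x_j,r)$, uniformly for large $j$. By (\ref{rescaled}) the same is true of $F_j$. The $g_j$ are $\kappa$-noncollapsed with a fixed $\kappa$, which bounds the injectivity radius at $x_j$ from below. Hence a subsequence of $(M,g_j,F_j,x_j)$ converges smoothly to a complete $\kappa$-noncollapsed limit $(X,h,F,x_\infty)$ with
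$$
\Ric+\nabla^2F=0,\qquad R\in\K,\qquad |R|\le c_n .
$$
Its curvature at $x_\infty$ is $R_\infty$ in a suitable frame. Since $\Delta_FS=-2|\Ric|^2\le0$ and $S(x_\infty)=s>0$, the strong maximum principle gives $S>0$ on $X$. This proves (\ref{claim}).

By (\ref{claim}) and compactness, there is $a\in(\frac12,1)$ such that $v\le a^2s$ on $E\cap\{s\ge\frac14\}$. On $E\cap\{s\le\frac14\}$ we have
$$
v-a^2s\le(1-a^2)s\le\tfrac14(1+a)(1-a)<a(1-a).
$$
So $E$ lies in the open set $\{v<a^2s+a(1-a)\}$. Then some $E_{j_0}$ lies in this open set too, and its compactness provides $\sigma$.
\end{proof}

In the next statement it is essential that $L$ does not depend on the cone.

\begin{proposition}\label{prop}
Let $M^n$, $n\ge5$, be a gradient shrinking soliton with nonnegative isotropic curvature. There are $\delta\in(0,\theta_0]$ and $L<\infty$ with the following property. If $\C\supset\K_\delta$ is an invariant cone and $R\in\C$ on $\{f\le L\}$, then $R\in\C$ on $M$.
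\end{proposition}

\begin{proof}
If $M$ is compact, take $L=\max f$. Otherwise let $a,\sigma,j_0$ be given by Lemma \ref{limit}, and set
$$
\delta=\min\Big\{\frac1{j_0},\frac{\sigma}{4(n-1)}\Big\},\qquad L=\max\Big\{j_0,\frac n{2\sigma}\Big\}.
$$
Let $\ell$ be the defect of $R$ with respect to $\C$. Since $\delta\le\theta_0$, the tensor $R+2\delta SI$ has scalar curvature at most $2S$. As $R\in\K$, this tensor belongs to $\K_\delta\subset\C$. Therefore $\ell\le2\delta S\le2\delta f$, and $2(n-1)\ell\le\sigma f$.

Consider a point where $\ell>0$, so that $f>L$ there. Choose $\varphi\in\Phi(\C)$ with $\varphi(R)=-\ell$. Since $\Phi(\C)\subset\Phi(\K_{1/j_0})$, Lemma \ref{limit} gives
$$
2\varphi(\Ric\owedge g)+2(n-1)\ell\le a^2S+a(1-a)f-\sigma f\le W_a .
$$
By (\ref{defect}), $-\varphi(\Delta_fR)\ge(1-W_a)\ell$. Lemma \ref{vanish} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
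For $n=4$ both parts are proved in \cite{LNW}. Let $n\ge5$. For (i), Proposition \ref{special}(a) allows us to assume that the isotropic curvature is positive, the flat case being trivial.

We first check that $\lambda_1+\lambda_2>0$, where $\lambda_1\le\dots\le\lambda_n$ are the eigenvalues of $\Ric$ (compare \cite[Lemma 4.1]{LN}). We know that $\lambda_1+\lambda_2\ge0$. Suppose that equality holds at $x$. Take a corresponding eigenbasis at $x$, extend it by radial parallel transport, and put $\mu_k=R_{1k1k}+R_{2k2k}$ for $k\ge3$. The function $R_{11}+R_{22}$ has a zero minimum at $x$, so by (\ref{eqs})
\begin{equation}\label{two}
0\le\Delta_f(R_{11}+R_{22})=-2\sum_{k\ge3}\mu_k\lambda_k\qquad\text{at }x.
\end{equation}
For $k\ge3$ we have $\lambda_k\ge\lambda_2\ge0$, and $\sum_{k\ge3}\lambda_k=S>0$. Moreover $\lambda_k\le S/2$. Indeed, $S-2\lambda_k$ is the scalar curvature of the restriction of $R$ to $e_k^\perp$, which has dimension at least four and nonnegative isotropic curvature. Let $\mu_p\le\mu_q$, $p\ne q$, be the two smallest of the $\mu_k$. Applying (\ref{iso}) to the frames $\{e_1,e_2,e_p,\pm e_q\}$ gives $\mu_p+\mu_q>0$. Therefore
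$$
\sum_{k\ge3}\mu_k\lambda_k\ge\mu_p\lambda_p+\mu_q(S-\lambda_p)\ge\tfrac12(\mu_p+\mu_q)S>0,
$$
which contradicts (\ref{two}).

Thus $\xi(R)>0$ at every point, for every $\xi\in\Xi$. Let $\delta$ and $L$ be as in Proposition \ref{prop}. The set $\{f\le L\}$ is compact, so $R\in\K_\theta$ on it for some $\theta\in(0,\delta]$. By Theorem \ref{bt}(a) there is $\beta$ with
$$
\K_\delta\subset\K_\theta\subset\hat\C(\beta).
$$
Proposition \ref{prop} shows that $R\in\hat\C(\beta)$ on all of $M$. Now (i) follows from Proposition \ref{special}(b).

For (ii), write the universal cover as $N\times\R^k$. As $S>0$, we have $\dim N\ge2$. If $k\ge2$, a frame with $e_1,e_2$ tangent to $N$ and $e_3,e_4$ tangent to $\R^k$ is null. Hence $k\le1$. Then $N$ is a compact simply connected Einstein manifold of dimension at least four with positive isotropic curvature. By Theorem \ref{einstein} it is a round sphere.
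\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The tensors with nonnegative isotropic curvature form an invariant cone \cite{H97,BS1,Ng} with $I$ in its interior. Let $\ell$ be the defect of $R$ with respect to this cone. At a point where $\ell>0$ we have $f>n+28n|R|$, and $\ell=-\xi(R)$ for some $\xi$ of the form (\ref{xi1}). Hence $\ell\le\frac32|R|\le f$, and by (\ref{pot})
$$
2\xi(\Ric\owedge g)+2(n-1)\ell\le7(n-1)|R|\le\tfrac14(f-n)\le W_{1/2}.
$$
By (\ref{defect}) and Lemma \ref{vanish}, the isotropic curvature is nonnegative everywhere. So Theorem \ref{main}(i) applies.
\end{proof}

\end{document}
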